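\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Test}{\mathsf{Test}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tail}{tail}

\begin{document}

\title{The Limits of Cryptography in White-Box Adversarial Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
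\maketitle

\begin{abstract}
We study how much cryptography can help a streaming algorithm whose state is visible to an adaptive adversary. When the adversary runs in polynomial time, lattice assumptions give algorithms that beat all deterministic ones, and the lower bounds known for unbounded adversaries no longer apply. We give two polynomial-time attacks that work against arbitrary efficient algorithms, whatever cryptography they use, and also in the random oracle model. The first shows that an $\alpha$-approximation to the number of non-zero entries of a length-$n$ vector requires $\Omega((n/\alpha)\log n)$ bits, so the tradeoff achieved by Feng and Woodruff is optimal. The second shows that for every $p>0$, approximating the $\ell_p$ norm requires $\Omega(n)$ bits, even if a polynomial approximation factor is allowed. For streams without deletions, we show that every frequency moment other than $F_1$ requires $\Omega(n)$ bits for a constant-factor approximation, and we determine the whole tradeoff, up to logarithmic factors, for $p\ge 1/2$. We also prove a general derandomization theorem for such streams: a robust algorithm for any statistic that is Lipschitz in total variation distance can be replaced by a deterministic algorithm with nearly the same space.
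\end{abstract}

\newpage

\section{Introduction}

A streaming algorithm reads a long sequence of updates once and must answer a question about the data from a small summary \cite{AMS99}. In the \emph{turnstile} model, the data is a vector $x\in\mathbb{Z}^n$ that starts at zero. Each of $m\le\poly(n)$ updates adds an integer to one coordinate, and all updates and entries are bounded in absolute value by some $M\le\poly(n)$. In the \emph{insertion-only} model, every update adds $1$. The most studied statistics are the support size $F_0=\|x\|_0$ and the moments $F_p=\|x\|_p^p$. An $\alpha$-approximation to a quantity $F$ is a number in $[F,\alpha F]$.

For $p\le 2$, polylogarithmic space gives a constant-factor approximation to $F_p$ when the stream is fixed in advance. This remains true against a \emph{black-box} adversary, who chooses updates after seeing earlier answers \cite{BJWY22}, and it was recently shown to be true even when that adversary may delete \cite{GLW26a,GLW26b}.

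A \emph{white-box} adversary \cite{ABJ22} sees the state of the algorithm as well. If its computation is unlimited, strong lower bounds are known. Ajtai et al.\ \cite{ABJ22} proved that for $p\neq 1$, some constant-factor approximation to $F_p$ needs $\Omega(n)$ bits, and Efremenko, Kol, Saxena, and Zhang \cite{EKSZ26} extended this to every constant factor. Lower bounds for unlimited adversaries, however, can be false for efficient ones. Testing whether $x=0$ needs $\Omega(n)$ bits against an unlimited adversary, while a short collision-resistant hash suffices against a polynomial-time adversary. Using such hashes, Feng and Woodruff \cite{FW23} gave robust algorithms for sparse and low-rank recovery, and an $n^{\eps}$-approximation to $\|x\|_0$ in $\tO(n^{1-\eps})$ bits.\footnote{The notations $\tO$ and $\tilde\Omega$ hide factors polynomial in $\log n$.} They asked whether this tradeoff is optimal, whether anything similar is possible for $\ell_p$ norms and other statistics, and whether approximately sparse vectors can be handled.

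Behind these questions is a more basic one: can cryptography take the place of hidden randomness in approximation algorithms? We show that for these statistics it cannot.

\subsection{The White-box Adversarial Streaming Model}

\begin{defn}[White-box Game]\label{def:game}
An $s$-bit streaming algorithm consists of randomized procedures $\mathsf{Init}$, $\mathsf{Update}$, and $\mathsf{Query}$, and has states in $\{0,1\}^s$. It plays the following game with an adversary.
\begin{enumerate}
\item The algorithm sets $\sigma_0\gets\mathsf{Init}()$.
\item For $t=1,\ldots,m$, the adversary chooses an update $u_t$, knowing all earlier states and coins. The algorithm sets $\sigma_t\gets\mathsf{Update}(t,\sigma_{t-1},u_t)$ using fresh coins.
\item The algorithm answers $\mathsf{Query}(\sigma_m)$. The adversary wins if this answer is wrong.
\end{enumerate}
An adversary is \emph{efficient} if it takes $\poly(n)$ steps, where running $\mathsf{Update}$ or $\mathsf{Query}$ on its own copy of a state counts as one step. The algorithm is \emph{robust} if no efficient adversary wins with probability more than $1/3$.
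\end{defn}

If the algorithm runs in polynomial time, then an efficient adversary is an ordinary polynomial-time adversary. Thus our lower bounds ask only that the adversary can afford to run the algorithm polynomially many times. The algorithms of \cite{FW23} satisfy a stronger requirement, namely correctness at all times with negligible failure probability, so the lower bounds apply to that requirement too.

\subsection{Random Oracle Model}

We allow the three procedures to share a read-only object $\omega$, which is drawn from an arbitrary distribution before the game and is not counted in the space. It may be a random oracle, as in \cite{ABJ22,FW23}, or a hash key, as in \cite{FJW24}. It may also be the output of a trusted setup, such as an obfuscated program. Our attacks use $\omega$ only by running the algorithm, so no cryptographic assumption can circumvent them.

\subsection{Our Contributions}

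Table~\ref{tab:sum} lists our lower bounds. All are unconditional, and none assumes that the algorithm is a linear sketch or has any other structure.

\begin{table}[t]
\caption{Space in bits against efficient white-box adversaries. Here $\alpha$ is the approximation factor. The first two upper bounds use cryptography and the others are deterministic. The insertion-only bounds omit an additive $O(\log n)$.}
\label{tab:sum}
\begin{center}\small
\begin{tabular}{llll}
\toprule
Problem & Stream & Upper bound & Our lower bound\\
\midrule
$\ell_0$ norm & turnstile & $\tO(n/\alpha)$ \cite{FW23,FJW24} & $\Omega((n/\alpha)\log 2M)$\\
Sparsity $\le k$ versus $>K$ & turnstile & $\tO(k)$ \cite{FW23,FJW24} & $\Omega(k\log(nM/K))$\\
$\ell_p$ norm, $p>0$, $\alpha=\poly(n)$ & turnstile & $O(n\log n)$ & $\Omega(n)$\\
Detecting approximate sparsity & turnstile & $O(n\log n)$ & $\Omega(n)$\\
$F_p$, $p>1/2$, $p\neq1$ & insertion-only & $\tO(n/\alpha^{1/|1-p|})$ & $\Omega(n/\alpha^{1/|1-p|})$\\
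$F_{1/2}$ & insertion-only & $\tO(n/\alpha^{2})$ & $\tilde\Omega(n/\alpha^2)$\\
$F_p$, $0\le p<1/2$ & insertion-only & $\tO(n/\alpha^{1/(1-p)})$ & $\Omega(n/\alpha^2)$\\
\bottomrule
\end{tabular}
\end{center}
\end{table}

\subsubsection{Turnstile Streams}

We first settle the complexity of $\ell_0$ estimation.

\begin{theorem}[Informal; see Corollary~\ref{cor:l0}]
A robust $\alpha$-approximation algorithm for $\|x\|_0$ uses $\Omega((n/\alpha)\log 2M)$ bits.
\end{theorem}

The algorithm of \cite{FW23} recovers $x$ exactly when it is $(n/\alpha)$-sparse, and otherwise reports only that it is dense. The theorem says that nothing better is possible. For $M=n^{\Omega(1)}$ and $\alpha\le n^{1-\Omega(1)}$, the bound is tight up to a constant factor under a standard lattice assumption (Remark~\ref{rem:l0}). The same attack gives a lower bound for the robust property-preserving hash functions of Boyle, LaVigne, and Vaikuntanathan \cite{BLV19} (Corollary~\ref{cor:pph}).

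For $p>0$ there is no tradeoff at all.

\begin{theorem}[Informal; see Corollary~\ref{cor:lp}]
For every $p\in(0,\infty]$ and every $\alpha\le\poly(n)$, a robust $\alpha$-approximation algorithm for $\|x\|_p$ uses $\Omega(n)$ bits, already on streams of $O(\alpha^2n\log n)$ updates of the form $\pm1$.
\end{theorem}

Together with \cite{GLW26a}, this separates black-box from white-box adversaries exponentially for $\ell_2$ estimation, even when both are efficient. Efficient attacks were known against linear sketches \cite{HW13,GLW24,CS26}, and against Gaussian sketches of bounded integer vectors \cite{BRVV25}. Such attacks do not settle the question for general algorithms, as the non-linear algorithm of \cite{GLW26a} illustrates.

We also show that $\Omega(n)$ bits are needed to tell a vector that is extremely close to $1$-sparse from one that is far from all sparse vectors (Corollary~\ref{cor:approx}). The ability to detect dense inputs, which is the main feature of the recovery algorithms of \cite{FW23}, therefore does not extend to approximate sparsity.

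\subsubsection{Insertion-Only Streams}

\begin{theorem}[Informal; see Theorem~\ref{thm:ins}]
For every $p\ge0$ with $p\ne1$, a robust constant-factor approximation to $F_p$ requires $\Omega(n)$ bits in insertion-only streams. For $p\ge1/2$, the deterministic Misra--Gries algorithm is optimal up to logarithmic factors for every approximation factor.
\end{theorem}

This strengthens the $F_p$ lower bounds of \cite{ABJ22,EKSZ26} from unlimited to efficient adversaries. Tradeoffs of this form were proved for deterministic algorithms by Chakrabarti and Kale \cite{CK16}. Our last result covers a general class of statistics.

\begin{theorem}[Informal; see Theorem~\ref{thm:det}]
Let $f$ be a function of the empirical distribution $x/\|x\|_1$ that is $1$-Lipschitz in total variation distance. If a robust algorithm estimates $f$ to within $\eps$ using $s$ bits, then a deterministic algorithm estimates $f$ to within $8\eps$ using $\tO(s/\eps^4)$ bits.
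\end{theorem}

Examples include the distance to any given set of distributions, and the optimal average loss in any problem with losses in $[0,1]$, such as clustering in a bounded metric or constraint satisfaction. Some continuity assumption is needed: a hash can test whether all frequencies are exactly equal, which takes $\Omega(n)$ bits deterministically.

\subsubsection{Techniques}

Neither attack looks for two inputs with the same state, since cryptography can make that infeasible. Each starts from an oblivious random stream, on which the algorithm must usually give a certain answer. By simulation, the adversary estimates the probability of that answer if the rest of the stream were generated obliviously. It then changes the data while keeping this probability high. Using estimated conditional expectations in this way is familiar from tampering attacks and from computational concentration of measure \cite{ACM14,MM19,EMM20}. Those attacks change an output while altering the input very little. We need to preserve an output while altering the input a great deal, and this is where the space bound enters.

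The \emph{resampling attack} (Section~\ref{sec:resample}) replaces the coordinates of a random string one at a time. Most replacements are heat-bath steps, which favor values that the algorithm will accept. A small random fraction are uniformly random. If an $s$-bit state could hold many coordinates in place, then the uniform steps would add much more than $s$ bits of entropy to the string, and a potential function shows that they cannot.

The \emph{steering attack} (Section~\ref{sec:steer}) uses the fact that at each time there are only $2^s$ states, and so only $2^s$ rankings of the possible updates. As in Newman's theorem \cite{New91}, a random sample of size roughly $s$ represents all of these rankings at once. The adversary can then take most of its updates from the sample and use the others to compensate.

\section{Preliminaries}

\paragraph{Notation.} Logarithms and entropies $H$ are in base $2$. We write $\tv$ for total variation distance, $\dist$ for Hamming distance, and $e_i$ for the standard basis vectors. Throughout, $n$ is sufficiently large, $1\le s\le\poly(n)$, and implied constants may depend on $p$. Adversaries may have $\poly(n)$ bits of advice; this matters only in Section~\ref{sec:det}. We let them sample exactly from explicit distributions. Rounding probabilities to $\poly(n)$ bits causes exponentially small errors, which the slack in our constants absorbs.

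\subsection{Sampling}

\begin{lem}\label{lem:est}
Estimate the probabilities of $r$ events, each by its frequency in $\lceil r/\eta^2\rceil$ independent trials. Then the largest of the $r$ errors has expectation at most $\eta$.
\end{lem}

\begin{proof}
Each estimate has variance at most $\eta^2/r$, so the square of the largest error has expectation at most $\eta^2$.
\end{proof}

\begin{lem}\label{lem:emp}
Let $\mu$ be a distribution on a finite set $\cU$, let $m\ge2500|\cU|/\eps^2$, and let $\hat\mu$ be the empirical distribution of a random sequence $u_1,\ldots,u_m\in\cU$.
\begin{enumerate}
\item[(a)] If the $u_t$ are i.i.d.\ from $\mu$, then $\tv(\hat\mu,\mu)\le\eps$ with probability at least $0.99$.
\item[(b)] If the law of each $u_t$ given the past is within total variation distance $\eps$ of $\mu$, then $\tv(\hat\mu,\mu)\le3\eps$ with probability at least $0.98$.
\end{enumerate}
\end{lem}

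\begin{proof}
In (a), $\E\,\tv(\hat\mu,\mu)\le\frac12\sum_u\sqrt{\mu(u)/m}\le\frac12\sqrt{|\cU|/m}\le\eps/100$, and we apply Markov's inequality. In (b), couple the sequence step by step with i.i.d.\ samples $u'_t\sim\mu$, so that $u_t\ne u'_t$ has conditional probability at most $\eps$. By the Azuma--Hoeffding inequality, there are more than $2\eps m$ disagreements with probability at most $e^{-2\eps^2m}\le0.01$. Now apply (a) to the $u'_t$.
\end{proof}

\subsection{Entropy}

We use two standard facts; see, e.g., \cite{CT06}.

\begin{lem}[Gibbs Variational Principle]\label{lem:gibbs}
Let $w:[q]\to\mathbb{R}$ and $\beta>0$. Among all distributions $\nu$ on $[q]$, the quantity $\beta\,\E_{a\sim\nu}w(a)-H(\nu)$ is minimized by $\pi(a)\propto2^{-\beta w(a)}$.
\end{lem}

\begin{lem}[Fano's Inequality]\label{lem:fano}
Let $A\in[q]$ and $U$ be random variables, and let $A'\in[q]$ be computed from $U$ and independent coins. Then $\log q-H(A\mid U)\ge\Pr[A'=A]\log q-1$.
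\end{lem}

\section{Sparsity and the $\ell_0$ Norm}\label{sec:resample}

\subsection{The Resampling Attack}

Consider randomized procedures $\Enc$ and $\Test$ that share $\omega$. The first maps a string $X\in[q]^d$ to a sketch $\sigma\in\{0,1\}^s$. The second takes $\sigma$ and a string $Y\in[q]^d$ and accepts or rejects. Let $N_\rho(X)$ be obtained from $X$ by replacing each coordinate, independently with probability $\rho$, by a uniformly random symbol. We show that if a short sketch tolerates this noise, then one can efficiently find an accepted string that is far from $X$.

\begin{theorem}\label{thm:resample}
Let $q\ge2^{20}$, $\rho\in(0,1)$, and $1\le s\le10^{-4}\rho d\log q$. Let $X$ be uniform on $[q]^d$ and independent of $\omega$, and let $\sigma=\Enc(X)$. Suppose that $\Test(\sigma,N_\rho(X))$ rejects with probability at most $0.44$. There is an attack that, given $X$ and $\sigma$, uses $\poly(d,q)$ steps and calls to $\Test$, and outputs $Y$ such that
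\[
\Pr\big[\dist(X,Y)>d/2\text{ and }\Test(\sigma,Y)\text{ accepts}\big]\ge0.4 .
\]
\end{theorem}

Fix $\omega$ for now. For $0\le i\le d$, let $W_i(\sigma,y)$ be the probability that $\Test(\sigma,\cdot)$ rejects after the noise is applied to coordinates $i+1,\ldots,d$ of $y$. Write $y^{i\gets a}$ for $y$ with coordinate $i$ set to $a$, and $y_{-i}$ for $y$ with coordinate $i$ removed. Then
\begin{equation}\label{eq:rec}
W_{i-1}(\sigma,y)=(1-\rho)\,W_i(\sigma,y)+\frac{\rho}{q}\sum_{a\in[q]}W_i(\sigma,y^{i\gets a}).
\end{equation}
We first analyze Algorithm~\ref{alg:resample} with the exact values $W_i$.

\begin{algorithm}[ht]
\caption{Resample($X$, $\sigma$, $\rho$, $\beta$)}\label{alg:resample}
\KwData{A string $X\in[q]^d$, its sketch $\sigma$, a noise rate $\rho$, and a parameter $\beta>0$.}
$Y\gets X$\;
\For{$i=1,\ldots,d$}{
  Draw a fresh bit $B_i$ with $\Pr[B_i=1]=\rho$\;
  \eIf{$B_i=1$}{draw $a\in[q]$ uniformly\;}{draw $a\in[q]$ with probability proportional to $2^{-\beta W_i(\sigma,Y^{i\gets a})}$\;}
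  $Y_i\gets a$\;
}
\Return $Y$\;
\end{algorithm}

\begin{lem}\label{lem:potential}
Let $\delta=\E\,W_0(\sigma,X)$. The output $Y$ of Algorithm~\ref{alg:resample} satisfies
\[
\E\,W_d(\sigma,Y)\le\delta+\frac{s}{\beta}
\qquad\text{and}\qquad
\frac1d\sum_{i=1}^d\Pr[Y_i=X_i]\le\frac{1}{\log q}\Big(1+\frac{s+\beta\delta}{\rho d}\Big).
\]
\end{lem}

\begin{proof}
Let $Y^{(i)}$ be the string after round $i$, with $Y^{(0)}=X$, and let $Z_i=(\sigma,B_1,\ldots,B_i)$. Define
\[
\Phi_i=d\log q-H(Y^{(i)}\mid Z_i)+\beta\,\E\,W_i(\sigma,Y^{(i)}).
\]
Since $X$ is uniform and $\sigma$ has $s$ bits, $\Phi_0\le s+\beta\delta$. Also $\Phi_d\ge\beta\,\E\,W_d(\sigma,Y)$.

Consider round $i$. Before this round, coordinate $i$ still equals $X_i$, and the round changes no other coordinate. Put
\[
U=(Z_{i-1},Y^{(i-1)}_{-i}),\qquad h_i=\log q-H(X_i\mid U)\ge0 .
\]
The function $w_U(a)=W_i(\sigma,(Y^{(i-1)})^{i\gets a})$ is determined by $U$. Let $\bar w_U$ be its average over $[q]$. Let $\pi_U(a)\propto2^{-\beta w_U(a)}$, and let $\nu_U$ be the law of $X_i$ given $U$. The bit $B_i$ is independent of $(U,X_i)$. Hence, with $R=H(Y^{(i-1)}_{-i}\mid Z_{i-1})$, the chain rule gives
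\begin{align*}
H(Y^{(i-1)}\mid Z_{i-1})&=R+\E\,H(\nu_U),\\
H(Y^{(i)}\mid Z_i)&=R+\rho\log q+(1-\rho)\,\E\,H(\pi_U).
\end{align*}
By \eqref{eq:rec} and by the definition of the round, respectively,
\begin{align*}
\E\,W_{i-1}(\sigma,Y^{(i-1)})&=\rho\,\E\,\bar w_U+(1-\rho)\,\E\langle\nu_U,w_U\rangle,\\
\E\,W_i(\sigma,Y^{(i)})&=\rho\,\E\,\bar w_U+(1-\rho)\,\E\langle\pi_U,w_U\rangle .
\end{align*}
Combining these four identities with $\E\,H(\nu_U)=\log q-h_i$, we get
\[
\Phi_i-\Phi_{i-1}=-\rho h_i+(1-\rho)\,\E\Big[\big(\beta\langle\pi_U,w_U\rangle-H(\pi_U)\big)-\big(\beta\langle\nu_U,w_U\rangle-H(\nu_U)\big)\Big].
\]
The expression in square brackets is never positive, by Lemma~\ref{lem:gibbs}. Summing over $i$ gives
\begin{equation}\label{eq:main}
\beta\,\E\,W_d(\sigma,Y)+\rho\sum_{i=1}^dh_i\le s+\beta\delta .
\end{equation}
Both terms on the left are non-negative, which proves the first claim. The final value $Y_i$ is chosen in round $i$ from $U$ and fresh coins, so Lemma~\ref{lem:fano} gives $h_i\ge\Pr[Y_i=X_i]\log q-1$. Substituting this in \eqref{eq:main} proves the second claim.
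\end{proof}

The distribution $\nu_U$ may be infeasible to compute, for instance when $\sigma$ contains a hash of $X$. It appears only in the analysis.

\begin{proof}[Proof of Theorem~\ref{thm:resample}]
Set $\beta=100s$, apply Lemma~\ref{lem:potential} for each $\omega$, and average over $\omega$. The output is rejected with probability at most $0.45$. The expected fraction of coordinates on which $X$ and $Y$ agree is at most
\[
\frac1{\log q}+\frac{101s}{\rho d\log q}\le0.05+0.0101 .
\]
By Markov's inequality, $\Pr[\dist(X,Y)\le d/2]\le0.13$. So the exact attack succeeds with probability at least $0.42$.

To implement round $i$, estimate the $q$ values $W_i(\sigma,Y^{i\gets a})$ by sampling the noise and running $\Test$. Use Lemma~\ref{lem:est} with $\eta=1/(200\beta d)$. If the largest error is $\xi$, then each symbol is drawn with at least $2^{-2\beta\xi}$ times its correct probability, so the distribution changes by at most $2\beta\xi$ in total variation. Over $d$ rounds, the implemented and exact attacks can be coupled to agree except with probability $2\beta\eta d=0.01$. As $\beta\le d\log q$, the cost is $\poly(d,q)$.
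\end{proof}

\subsection{Applications of the Resampling Attack}

\subsubsection{Estimating the $\ell_0$ Norm}

\begin{theorem}\label{thm:sparse}
Let $1\le k\le K\le2^{-22}n$ and $M\ge1$ be integers. A robust turnstile algorithm that distinguishes $\|x\|_0\le k$ from $\|x\|_0>K$ uses $\Omega(k\log(nM/K))$ bits, already on streams of length $4K$.
\end{theorem}

\begin{proof}
Let $d=2K$, $b=\lfloor n/d\rfloor$, and $q=bM$. Then $q\ge nM/(4K)\ge2^{20}$ and $q\le\poly(n)$. Identify $[q]$ with $[b]\times[M]$. For $X\in[q]^d$ with $X_i=(j_i,a_i)$, define
\[
\phi(X)=\sum_{i=1}^da_i\,e_{(i-1)b+j_i}.
\]
Each symbol has its own block of $b$ coordinates, so
\[
\dist(X,Y)\le\|\phi(X)-\phi(Y)\|_0\le2\dist(X,Y).
\]
Let $\Enc(X)$ be the state of the algorithm after the $d$ updates that add $\phi(X)$. Let $\Test(\sigma,Y)$ continue from $\sigma$ with the $d$ updates that subtract $\phi(Y)$, and accept if the answer is ``at most $k$.'' All entries stay in $[-M,M]$.

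Set $\rho=k/(20d)$. For $Y=N_\rho(X)$, the final vector has expected support size at most $k/10$, so it is $k$-sparse with probability at least $0.9$. This stream is generated efficiently, so by robustness $\Test$ rejects with probability at most $1/3+0.1<0.44$.

Suppose that $s\le10^{-4}\rho d\log q$. An adversary adds $\phi(X)$ for a uniform $X$, reads the state $\sigma$, computes $Y$ by Theorem~\ref{thm:resample}, and subtracts $\phi(Y)$. With probability at least $0.4$, the answer is ``at most $k$'' although $\|x\|_0>d/2=K$. This contradicts robustness. Hence $s>10^{-4}(k/20)\log q$.
\end{proof}

\begin{cor}\label{cor:l0}
For $1\le\alpha\le2^{-23}n$, a robust turnstile algorithm that gives an $\alpha$-approximation to $\|x\|_0$ uses $\Omega((n/\alpha)\log2M)$ bits.
\end{cor}

\begin{proof}
Take $K=\lfloor2^{-22}n\rfloor$ and $k=\lfloor K/\alpha\rfloor\ge1$. The estimate is at most $K$ if $\|x\|_0\le k$, and exceeds $K$ if $\|x\|_0>K$.
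\end{proof}

\begin{rem}\label{rem:l0}
The scheme of \cite{FW23}, with the polynomial-time security reduction used in \cite{HLTW22,FJW24}, gives a matching upper bound. Keep $2k$ Reed--Solomon syndromes of $x$ modulo a prime larger than $\max(n,2M)$, together with a hash based on the Short Integer Solution (SIS) problem. Decode a $k$-sparse candidate with bounded entries, and accept it only if its hash matches. A wrong acceptance gives the adversary a collision. In the random oracle model, under polynomial hardness of SIS, the space is $O(k\log n)+n^c$ for any constant $c>0$. Taking $k=\lceil n/\alpha\rceil$, the complexity of $\ell_0$ estimation is $\Theta((n/\alpha)\log n)$ whenever $M=n^{\Omega(1)}$ and $\alpha\le n^{1-\Omega(1)}$.
\end{rem}

\subsubsection{Property-Preserving Hashing}

\begin{defn}[Robust Hashing for Gap Hamming Distance \cite{BLV19}]
Consider a distribution over polynomial-time functions $h:\{0,1\}^n\to\{0,1\}^s$, with a polynomial-time evaluator that receives $(h,h(y),h(z))$ and must distinguish $\dist(y,z)\le k$ from $\dist(y,z)>K$. The family is robust if every polynomial-time adversary, given $h$, finds a pair on which the evaluator errs with only negligible probability.
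\end{defn}

\begin{cor}\label{cor:pph}
For $1\le k\le K\le2^{-22}n$, every such robust family has $s=\Omega(k\log(n/K))$.
\end{cor}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:sparse} with $M=1$, $\omega=h$, and $\Enc(X)=h(\phi(X))$, letting $\Test(\sigma,Y)$ run the evaluator on $(h,\sigma,h(\phi(Y)))$.
\end{proof}

For the exact predicate, where $K=k$, Holmgren, Liu, Tyner, and Wichs \cite{HLTW22} achieve $O(k\log n)$ bits plus the length of a collision-resistant hash, and show that this is nearly optimal. By Corollary~\ref{cor:pph}, even a gap between $k$ and $n^{0.99}$ does not remove the $k\log n$ term. Without robustness, a constant multiplicative gap already allows polylogarithmic length.

\section{Norms and Other Statistics}\label{sec:steer}

\subsection{The Steering Attack}

Fix an $s$-bit algorithm, a stream length $m$, a set $\cU$ of at most $2n$ updates, a distribution $\mu$ on $\cU$, and a set $A$ of answers, which will be a single answer or an interval. For fixed $\omega$, let $V_t(\sigma)$ be the probability that the final answer lies in $A$, if the state after $t$ updates is $\sigma$ and the remaining updates are i.i.d.\ from $\mu$. Let
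\[
Q_t(\sigma,u)=\E\,V_t(\mathsf{Update}(t,\sigma,u)),\qquad\text{so that}\qquad V_{t-1}(\sigma)=\E_{u\sim\mu}Q_t(\sigma,u).
\]

\begin{defn}[Adequate Set]
A set $\cP$ of distributions on $\cU$ is \emph{adequate} for $\omega$ if, for every $t\in[m]$ and $\sigma\in\{0,1\}^s$, some $\nu\in\cP$ satisfies $\E_{u\sim\nu}Q_t(\sigma,u)\ge\E_{u\sim\mu}Q_t(\sigma,u)$.
\end{defn}

\begin{lem}\label{lem:steer}
Let $\cP$ be a non-empty set of distributions described by a linear program of size $\poly(n)$, chosen independently of $\omega$ and of the algorithm's coins. Let $\tau$ be the probability of an answer in $A$ on $m$ i.i.d.\ updates from $\mu$. Algorithm~\ref{alg:steer} is an efficient adversary, and it obtains an answer in $A$ with probability at least $\tau-\Pr[\cP\text{ is not adequate}]-0.01$.
\end{lem}

\begin{algorithm}[ht]
\caption{Steer($m$, $\mu$, $A$, $\cP$)}\label{alg:steer}
\KwData{A distribution $\mu$ on $\cU$, a set $A$ of answers, and a set $\cP$ of distributions on $\cU$.}
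\For{$t=1,\ldots,m$}{
  Read the current state $\sigma_{t-1}$\;
  For each $u\in\cU$, compute an estimate $\hat Q(u)$ of $Q_t(\sigma_{t-1},u)$ by simulation, using Lemma~\ref{lem:est} with $\eta=1/(200m)$\;
  Find $\nu_t\in\cP$ that maximizes $\E_{u\sim\nu_t}\hat Q(u)$\;
  Send an update $u_t\sim\nu_t$\;
}
\end{algorithm}

\begin{proof}
Each round consists of $\poly(n)$ simulations and one linear program. Fix $\omega$ and an adequate $\cP$. If the largest estimation error in round $t$ is $\xi$, then
\[
\E_{u\sim\nu_t}Q_t(\sigma_{t-1},u)\ge\max_{\nu\in\cP}\E_{u\sim\nu}Q_t(\sigma_{t-1},u)-2\xi\ge V_{t-1}(\sigma_{t-1})-2\xi .
\]
Thus $\E\,V_t(\sigma_t)\ge\E\,V_{t-1}(\sigma_{t-1})-2\eta$, and so $\E\,V_m(\sigma_m)\ge\E\,V_0(\sigma_0)-0.01$. The left side is the probability of an answer in $A$ under attack. The average of $\E\,V_0(\sigma_0)$ over $\omega$ is $\tau$, and the inadequate pairs $(\omega,\cP)$ contribute at most their probability to this average.
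\end{proof}

We use two kinds of adequate sets. Both concentrate the stream on a small random sample.

\begin{lem}\label{lem:adequate}
Fix $\omega$ and an integer $k\ge1$, and let $w_1,w_2,\ldots$ be i.i.d.\ from $\mu$.
\begin{enumerate}
\item[(a)] Let $\mu_S$ be the empirical distribution of $S=(w_1,\ldots,w_k)$. The set $\{\nu:\tv(\nu,\mu_S)\le\eps\}$ is adequate except with probability $m2^s|\cU|e^{-2\eps^2k}$.
\item[(b)] Let $S_\ell=\{w_1,\ldots,w_\ell\}$. The set $\{\nu:\nu(\cU\setminus S_\ell)\le k/\ell\text{ for all }\ell\in[n]\}$ is adequate except with probability $m2^sne^{-k}$.
\end{enumerate}
\end{lem}

\begin{proof}
There are at most $m2^s$ functions $g=Q_t(\sigma,\cdot)$, and they do not depend on the sample. We treat one such $g$ and take a union bound.

(a) There are at most $|\cU|$ non-empty sets of the form $\{g\le\theta\}$. By Hoeffding's inequality, except with probability $|\cU|e^{-2\eps^2k}$, we have $\mu_S\{g\le\theta\}\le\mu\{g\le\theta\}+\eps$ for all $\theta$. Form $\nu$ from $\mu_S$ by taking mass $\eps$ from the lowest values of $g$ and placing it on a maximizer of $g$. Then $\tv(\nu,\mu_S)\le\eps$, and for every $\theta<\max g$,
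\[
\nu\{g\le\theta\}=\max\big(0,\mu_S\{g\le\theta\}-\eps\big)\le\mu\{g\le\theta\}.
\]
So $g$ under $\nu$ stochastically dominates $g$ under $\mu$, and $\E_\nu g\ge\E_\mu g$.

(b) For $k<\ell\le n$, list $\cU$ in decreasing order of $g$, and take the shortest prefix of $\mu$-mass at least $k/\ell$. The set $S_\ell$ misses this prefix with probability at most $(1-k/\ell)^\ell\le e^{-k}$. If it meets the prefix, then
\begin{equation}\label{eq:hit}
\mu\{u:g(u)>\max\nolimits_{S_\ell}g\}\le k/\ell .
\end{equation}
For $\ell\le k$ this is trivial, so \eqref{eq:hit} holds for all $\ell\in[n]$ except with probability $ne^{-k}$. Define $\nu$ by drawing $u\sim\mu$ and replacing it with the first of $w_1,\ldots,w_n$ whose $g$-value is at least $g(u)$, if there is one. This never decreases $g$. The result lies outside $S_\ell$ only if $g(u)>\max_{S_\ell}g$, so $\nu$ belongs to the stated set by \eqref{eq:hit}.
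\end{proof}

\subsection{Applications of the Steering Attack}

\subsubsection{Norms in Turnstile Streams}

\begin{theorem}\label{thm:gap}
Let $10n\ln n\le m\le\poly(n)$ and $M\ge m$. Call $x$ \emph{small} if $\|x\|_\infty\le3\sqrt{(m/n)\ln n}$, and \emph{large} if at least $n/2000$ of its coordinates have absolute value at least $m/n$. A robust algorithm that distinguishes small from large vectors, on streams of $m$ updates from $\{\pm e_1,\ldots,\pm e_n\}$, uses $\Omega(n)$ bits.
\end{theorem}

\begin{proof}
Suppose that $s\le10^{-7}n$. Let $\mu$ be uniform on $\cU=\{\pm e_1,\ldots,\pm e_n\}$, and let $A$ be the answer ``small.'' On i.i.d.\ updates from $\mu$, each $x_i$ is a sum of independent centered terms bounded by $1$, with total variance $m/n$. Bernstein's inequality and a union bound show that $x$ is small with probability at least $1-2n^{-2}$. Hence $\tau\ge2/3-0.01$.

Let $\eps=0.01$ and $k=\lceil n/1000\rceil$. Run Algorithm~\ref{alg:steer} with the set from Lemma~\ref{lem:adequate}(a). This set is inadequate with probability at most $2mn2^se^{-2\cdot10^{-7}n}\le0.01$. So the answer is ``small'' with probability at least $2/3-0.03$.

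It remains to show that the resulting vector is usually large. The expected number of samples among $w_1,\ldots,w_k$ that share their coordinate with another sample is at most $k(k-1)/n\le k/1000$. So with probability at least $0.99$, the vector $v=\frac1k\sum_jw_j$ has at least $0.9k$ coordinates of absolute value $1/k$. By Lemma~\ref{lem:emp}(b), with probability at least $0.98$ the empirical distribution of the stream is within $3\eps$ of $\mu_S$, and then $\|x/m-v\|_1\le6\eps$. In that case $x/m$ and $v$ differ by more than $1/(2k)$ on at most $12\eps k=0.12k$ coordinates. When both events occur, at least $0.78k\ge n/2000$ coordinates satisfy $|x_i|\ge m/(2k)\ge m/n$. The adversary therefore wins with probability at least $2/3-0.06>1/3$.
\end{proof}

\begin{cor}\label{cor:lp}
Fix $p\in(0,\infty]$ and let $1\le\alpha\le\poly(n)$. For some $m=M=O(\alpha^2n\log n)$, a robust $\alpha$-approximation algorithm for $\|x\|_p$ uses $\Omega(n)$ bits. With $m=M=\poly(n)$, the same holds for every function $N$ satisfying $n^{-c}\|x\|_\infty\le N(x)\le n^c\|x\|_\infty$ for a constant $c$.
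\end{cor}

\begin{proof}
Small vectors have $\|x\|_p\le3n^{1/p}\sqrt{(m/n)\ln n}$, and large vectors have $\|x\|_p\ge(n/2000)^{1/p}m/n$. The ratio is $\Omega(\sqrt{m/(n\ln n)})$, which exceeds $\alpha$ for a suitable $m=O(\alpha^2n\log n)$. For $N$, the ratio is $\Omega(n^{-2c}\sqrt{m/(n\ln n)})$, and we increase $m$ accordingly.
\end{proof}

For example, approximating any Schatten norm of an $n\times n$ matrix within a polynomial factor requires $\Omega(n^2)$ bits.

\subsubsection{Detecting Approximate Sparsity}

Let $\tail_r(x)$ denote the $\ell_1$ distance from $x$ to the nearest vector with at most $r$ non-zero entries.

\begin{cor}\label{cor:approx}
Let $c=10^{-4}$ and $1/c<\alpha\le\poly(n)$. For suitable $m,M\le\poly(n)$, a robust turnstile algorithm that distinguishes $\tail_1(x)\le\|x\|_1/\alpha$ from $\tail_{cn}(x)\ge c\|x\|_1$, for $x\ne0$, uses $\Omega(n)$ bits.
\end{cor}

\begin{proof}
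Take $m=\lceil36\alpha^2n\ln n\rceil$ in Theorem~\ref{thm:gap}, let $M=2m$, and give the algorithm the update $me_1$ as part of its initialization. The final vector is $x'=me_1+x$. If $x$ is small, then $\|x'\|_1\ge m/2$ and $\tail_1(x')\le3\sqrt{mn\ln n}\le m/(2\alpha)$. If $x$ is large, then $\|x'\|_1\le2m$ and $\tail_{cn}(x')\ge(n/2000-cn-1)m/n\ge2cm$. So the algorithm distinguishes small from large vectors.
\end{proof}

\subsubsection{Moments in Insertion-Only Streams}

\begin{theorem}\label{thm:ins}
Fix $p\ge0$ with $p\ne1$. If a robust $s$-bit algorithm gives an $\alpha$-approximation to $F_p$ on insertion-only streams of length at most $\lceil9n\ln n\rceil$, then
\[
s+\log n=\begin{cases}
\Omega\big(n/\alpha^{1/|1-p|}\big)&\text{if }p>1/2,\\
\Omega\big(n/(\alpha\log2\alpha)^2\big)&\text{if }p=1/2,\\
\Omega\big(n/\alpha^2\big)&\text{if }p<1/2.
\end{cases}
\]
\end{theorem}

\begin{proof}
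Let $\mu$ be uniform on $\cU=[n]$. Take $m=\lceil9n\ln n\rceil$ if $p>1$, and $m=n$ if $p<1$. Let $k=s+\lceil\ln(100mn)\rceil$. It suffices to prove the bounds for $k$, and we may assume $200k\le n$. Run Algorithm~\ref{alg:steer} with the set from Lemma~\ref{lem:adequate}(b), which is inadequate with probability at most $0.01$. In both cases below we choose $A$ with $\tau\ge2/3-0.01$. Under attack, the answer is then both correct and in $A$ with probability at least $1/3-0.03$. Moreover, for each $\ell\in[n]$, the expected number of updates outside $S_\ell$ is at most $mk/\ell$.

\emph{The case $p>1$.} On i.i.d.\ updates, a Chernoff bound shows that all frequencies are at most $2m/n$ with probability at least $1-n^{-2}$. So we may take $A=[0,\alpha n(2m/n)^p]$. Under attack, with probability at least $0.99$, at least $m/2$ updates lie in $S_{200k}$. By convexity this implies $F_p\ge(200k)^{1-p}(m/2)^p$. With positive probability it happens together with a correct answer in $A$. Therefore $\alpha\ge4^{-p}(n/(200k))^{p-1}$, as required.

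\emph{The case $p<1$.} On i.i.d.\ updates, $\E F_0\ge(1-1/e)n$. By McDiarmid's inequality, $F_p\ge F_0\ge n/2$ with probability at least $0.99$. So we may take $A=[n/2,\infty)$. Let $B$ be the expectation of $F_p$ under attack. With probability at least $0.99$ we have $F_p\le100B$, and as above it follows that $100\alpha B\ge n/2$.

To bound $B$, put $S_\ell=[n]$ for $\ell>n$. Partition $[n]$ into $S_k$ and the sets $S_{2^{j+1}k}\setminus S_{2^jk}$ for integers $0\le j\le\log(n/k)$. The $j$-th of these has at most $2^{j+1}k$ elements and receives at most $n2^{-j}$ updates in expectation. A set of at most $a$ elements that receives $b$ updates contributes at most $\min(a^{1-p}b^p,b)$ to $F_p$, where this means $\min(a,b)$ for $p=0$. This bound is concave and non-decreasing in $b$, so Jensen's inequality gives
\[
B\le k^{1-p}n^p+\sum_{0\le j\le\log(n/k)}\min\big(2k^{1-p}n^p\,2^{(1-2p)j},\;n2^{-j}\big).
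\]
If $p>1/2$, the first terms in the minima decrease geometrically, and $B=O(k^{1-p}n^p)$. If $p=1/2$, they are all equal, and $B=O(\sqrt{kn}\log(2n/k))$. If $p<1/2$, use the first term when $2^j\le\sqrt{n/k}$ and the second otherwise. Both parts are geometric sums, and $B=O(\sqrt{kn})$. Substituting in $\alpha=\Omega(n/B)$ gives the three bounds.
\end{proof}

\begin{rem}
For $p\ge1/2$ these bounds are tight up to logarithmic factors. The Misra--Gries algorithm \cite{MG82} with $k$ counters writes $x=\hat x+r$ with $\hat x,r\ge0$, where $\hat x$ is stored and $r$ is discarded. The mass $R=\|r\|_1$ is known. Also $\|r\|_\infty\le R/k$, because items are discarded in groups of more than $k$ distinct elements. If $R>0$, it follows that $F_p(r)$ lies between $k^{1-p}R^p$ and $n^{1-p}R^p$. Since $F_p(x)=\Theta(F_p(\hat x)+F_p(r))$, this gives a deterministic $O((n/k)^{|1-p|})$-approximation in $O(k\log n)$ bits.
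\end{rem}

\subsection{Extension to All Lipschitz Statistics}\label{sec:det}

The steering attack makes a stream drawn mostly from a small sample look like a stream drawn from $\mu$. If an algorithm survives this, then the statistic must take nearly the same value on the sample and on $\mu$. We turn this observation into a deterministic algorithm. As in Definition~\ref{def:game}, space means the size of the state kept between updates. We make no claim about the running time of the deterministic algorithm.

\begin{theorem}\label{thm:det}
Let $f$ map distributions on $[n]$ to $[0,1]$, with $|f(\mu)-f(\nu)|\le\tv(\mu,\nu)$ for all $\mu,\nu$. Let $1/\poly(n)\le\eps\le1/8$ and $m=\lceil2500n/\eps^2\rceil$. Suppose that a robust $s$-bit algorithm estimates $f(x/m)$ to within $\eps$ on insertion-only streams of length $m$. Then for every $m'\ge2$, a deterministic algorithm estimates $f(x/\|x\|_1)$ to within $8\eps$ on all non-empty insertion-only streams of length at most $m'$, using
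\[
O\big((s+\log n)\,\eps^{-4}\log^2n\,\log^3m'\big)\text{ bits.}
\]
\end{theorem}

\begin{proof}
Let $k=\lceil(s+\ln(100mn/\eps))/\eps^2\rceil$, and define $F(\mu)=\E_{S\sim\mu^k}f(\mu_S)$.

\emph{Step 1: $|F(\mu)-f(\mu)|\le7\eps$ for every $\mu$.} Fix $\mu$ and let $A=[f(\mu)-2\eps,f(\mu)+2\eps]$. By Lemma~\ref{lem:emp}(a) and robustness, $\tau\ge2/3-0.01$. The set in Lemma~\ref{lem:adequate}(a) is inadequate with probability at most $\eps/100$ over $S$ and $\omega$. Hence, with probability at least $1-\eps$, the sample $S$ is such that the set is inadequate with probability at most $0.01$ over $\omega$.

Fix such an $S$ and run Algorithm~\ref{alg:steer}, with $\mu$, $\mu_S$, and $A$ as advice. The answer lies in $A$ with probability at least $2/3-0.03$. It is within $\eps$ of $f(x/m)$ with probability at least $2/3$. By Lemma~\ref{lem:emp}(b), $\tv(x/m,\mu_S)\le3\eps$ with probability at least $0.98$. These three events occur together with positive probability, so $|f(\mu_S)-f(\mu)|\le2\eps+\eps+3\eps$. The remaining samples contribute at most $\eps$ to $|F(\mu)-f(\mu)|$.

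\emph{Step 2: $F$ is controlled by a fixed family of averages.} For $w\in[n]^{k-1}$ and $u\in[n]$, let $\mu_{w,u}$ be the empirical distribution of the $k$-tuple $(w,u)$, and put
\[
g_w(u)=k\Big(f(\mu_{w,u})-\min_{u'\in[n]}f(\mu_{w,u'})\Big).
\]
Changing $u$ moves $\mu_{w,u}$ by at most $1/k$ in total variation, so $g_w$ takes values in $[0,1]$. Suppose that $|\E_\mu g_w-\E_\nu g_w|\le\eps$ for every $w$. In the definition of $F(\mu)$, replace the $k$ samples from $\mu$ by samples from $\nu$, one at a time. Conditioned on the other $k-1$ samples, each replacement changes the expectation by at most $\eps/k$. Hence $|F(\mu)-F(\nu)|\le\eps$.

\emph{Step 3: maintaining these averages deterministically.} We use the standard merge-and-reduce method; see, e.g., \cite{BCEG07}. Let $L=\lceil\log m'\rceil$, $\gamma=\eps/L$, and $b=\lceil\ln(2n^k)/\gamma^2\rceil$. Every list of $2b$ items has a sublist of $b$ items on which the average of every $g_w$ changes by at most $\gamma$. Indeed, pair the items and keep a random one from each pair. By Hoeffding's inequality, this fails with probability at most $2n^{k-1}e^{-2\gamma^2b}<1$.

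Keep buffers at levels $0,\ldots,L$, where an item at level $j$ has weight $2^j$. New items enter level $0$. When a buffer holds $2b$ items, move the lexicographically first good sublist to the next level and empty the buffer. This preserves the total weight. It changes the weighted sum of each $g_w$ by at most $\gamma$ times the weight moved. After $t\le m'$ updates, at most $t$ weight has left each of the levels $0,\ldots,L-1$, and none has left level $L$. So the weighted empirical distribution $\nu$ of the stored items satisfies $|\E_\nu g_w-\E_{x/t}\,g_w|\le L\gamma=\eps$ for all $w$.

The algorithm answers $F(\nu)$, which is within $8\eps$ of $f(x/t)$ by Steps 1 and 2. It stores $O(Lb)$ items of $O(\log n)$ bits each, which gives the stated bound.
\end{proof}

\section{Conclusion}

We gave two efficient white-box attacks that apply to arbitrary streaming algorithms. They show that the cryptographic algorithm for $\ell_0$ estimation is optimal, that no $\ell_p$ norm with $p>0$ can be approximated in sublinear space in turnstile streams, and that deterministic algorithms are nearly optimal for all Lipschitz statistics of insertion-only streams. One tradeoff remains open. For $F_p$ with $p<1/2$ in insertion-only streams, our lower bound $\Omega(n/\alpha^2)$ is nearly tight for constant $\alpha$, but falls short of the upper bound $\tO(n/\alpha^{1/(1-p)})$ for large $\alpha$. It would also be interesting to find the best approximation factor for $\ell_p$ norms as a function of the entry bound $M$, and to prove an analogue of Theorem~\ref{thm:det} for turnstile streams.

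\end{document}
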